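\documentclass[12pt]{amsart}
\usepackage{amssymb}

\def\Z{{\mathbb Z}}\def\T{{\mathbb T}}\def\R{{\mathbb R}}\def\C{{\mathbb C}}
\def\cA{{\mathcal A}}\def\CC{{\mathcal C}}\def\DD{{\mathcal D}}
\def\OO{{\mathcal O}}\def\PP{{\mathcal P}}\def\RR{{\mathcal R}}
\def\ZZ{{\mathcal Z}}\def\WW{{\mathcal W}}
\def\ep{\epsilon}\def\Leb{\mathrm{Leb}}\def\dist{\mathrm{dist}}
\def\lsim{\lesssim}\def\gsim{\gtrsim}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Main}{Theorem}
\renewcommand{\theMain}{\Alph{Main}}

\begin{document}

\title[KAM for large waves]
{KAM for Large Waves of the Non-Linear Schr\"odinger Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper is about the cubic Schr\"odinger equation
$$
i\dot u+\Delta u=V(x)u\pm|u|^2u,\qquad x\in\T^d,\quad d\ge1,
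$$
with a given analytic multiplicative potential $V$. The equation contains
neither a small parameter nor a free one. For $V=0$ it has travelling waves
of every size, and a Galilean transformation gives each of them a large
velocity. We prove a KAM theorem whose small quantity is the inverse of the
relative velocities. It yields a non-linear superposition principle:
\smallskip

{\it For $V=0$, the sum of a non-degenerate finite family of travelling waves
of arbitrary size, moving with typical large velocities, is uniformly close
for all time to an exact quasi-periodic solution. For plane waves, and for
concentrated solitons in dimension $d\le3$, the same holds for every analytic
potential.}
\smallskip

In particular the equation has KAM tori of every dimension and of arbitrary
amplitude, for every $V$. In the focusing case, with $d\le 3$, it has solutions
made of any number of solitons which collide infinitely often and survive.
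\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study the equation
$$
i\dot u+\Delta u=V(x)u+\sigma|u|^2u,\qquad x\in\T^d=\R^d/2\pi\Z^d,\qquad(*)
$$
where $\sigma=\pm1$ and $V:\T^d\to\R$ is analytic. Multiplying $u$ by a phase,
we may assume that $V$ has mean zero.

Eliasson and Kuksin \cite{EK} constructed linearly stable quasi-periodic
solutions for a model of $(*)$. In that model $Vu$ is replaced by a convolution
with adjustable coefficients, and the non-linearity is small. We treat $(*)$
itself, and we construct solutions that need not be close to those of any
linear or integrable equation.

\medskip
{\it Travelling waves.} For $V=0$, the function $e^{-i\Omega t}Q(x-ct)$
solves $(*)$ when
\begin{equation}\label{wave}
\Omega Q-ic\cdot\nabla Q+\Delta Q=\sigma|Q|^2Q .
\end{equation}
A {\it wave} is an analytic solution $Q$ of \eqref{wave}, together with a
subgroup $\Gamma\subset\Z^d$ which contains its Fourier support and whose real
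span $\R\Gamma$ contains $c$. The wave is {\it non-degenerate} if $iQ$ and the
derivatives of $Q$ along a basis of $\R\Gamma$ form a real basis of the kernel of
the linearization of \eqref{wave}, among functions with Fourier support in
$\Gamma$. It then belongs to an analytic family of waves parametrized by
$(\Omega,c)\in\R\times\R\Gamma$. Its {\it mass} $I$ is the mean value of $|Q|^2$.

There are two basic examples.
\begin{itemize}
\item {\it Plane waves}: $Q=\sqrt I$, $\Omega=\sigma I$, $\Gamma=\{0\}$.
\item {\it Solitons}: $\sigma=-1$, $d\le3$, $\Gamma=\Z^d$, $c=0$ and
$\Omega=-\lambda^2$ with $\lambda$ large. The profile $Q_\lambda$ is close to
$\lambda\phi(\lambda x)$, where $\phi$ is the ground state on $\R^d$
(Lemma~\ref{sol}).
\end{itemize}

\medskip
{\it Superposition.} Take $n$ non-degenerate waves
$(Q_a,\Omega_a,c_a,\Gamma_a)$ and vectors $p_1,\dots,p_n\in\Z^d$. Put
\begin{equation}\label{sum}
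\begin{gathered}
u^\circ(t,x)=\sum_{a=1}^n e^{i(p_a\cdot x-(|p_a|^2+\mu_a)t)}
\,Q_a\big(x-(2p_a+c_a)t\big),\\
\mu_a=\Omega_a+2\sigma\sum_{b\ne a}I_b .
\end{gathered}
\end{equation}
Each term is a Galilean transform of a wave, with its frequency shifted by the
mean field of the others. The function $u^\circ$ has
$n_*=\sum_a(1+\operatorname{rank}\Gamma_a)$ frequencies. We shall assume that
\begin{equation}\label{twist}
\det\big(\partial\mu_a/\partial\Omega_b\big)\ne0 .
\end{equation}

The {\it height} of a polynomial is the largest modulus of its coefficients. Let
$\gamma=\frac12\binom{nd+2}{2}^{-1}$. We call $p=(p_1,\dots,p_n)$
{\it $K$-generic} if all $|p_a|\le K$ and no non-zero integer polynomial of
degree $\le2$ and height $\le K^\gamma$ vanishes at $p$. There are $O(K^{1/2})$
such polynomials, and each vanishes at a fraction $O(1/K)$ of the points. So all
but a fraction $O(K^{-1/2})$ of the $p$ with $|p_a|\le K$ are $K$-generic.

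\begin{Main}\label{tA}
Let $V=0$, $d\ge1$, and take $n$ non-degenerate waves satisfying \eqref{twist}.
There are a neighborhood $\WW$ of their parameters $(\Omega_a,c_a)_{a\le n}$ and
constants $C,K_0$ with the following property.

For each $K\ge K_0$ and each $K$-generic $p$ there is a set $\WW'\subset\WW$,
$$\Leb(\WW\setminus\WW')\le C/K,$$
such that for all parameters in $\WW'$ equation $(*)$ has a smooth
quasi-periodic solution $u$ with
$$\sup_{t\in\R,\ x\in\T^d}|u(t,x)-u^\circ(t,x)|\le CK^{-\gamma}.$$
Its $n_*$ frequencies are those of $u^\circ$. They are rationally independent, and
the orbit of $u$ is dense in an invariant torus of dimension $n_*$.
\end{Main}

\begin{Main}\label{tB}
Let $V$ be any real analytic potential of mean zero, and let $n\ge1$. The
conclusion of Theorem~\ref{tA} holds
\begin{itemize}
\item[(i)] for plane waves of arbitrary masses $I_1,\dots,I_n>0$, in every
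dimension and for both signs $\sigma$;
\item[(ii)] for $\sigma=-1$, $d\le3$ and solitons
$Q_{\lambda_1},\dots,Q_{\lambda_n}$ with $\lambda\le\lambda_a\le2\lambda$, where
$\lambda\ge\lambda_0(n,d)$.
\end{itemize}
\end{Main}

Both follow from Theorem~\ref{kam}, which allows any polynomial
non-linearity $f(|u|^2)u$.

In case (ii) the centers $(2p_a+c_a)t$ are equidistributed in $(\T^d)^n$. So the
solitons collide infinitely often, in every combination, while crossing the
potential. Nevertheless the radiation stays uniformly $O(K^{-\gamma})$ forever, and no
soliton slows down or absorbs another. Statistical theories predict that typical
solutions of a non-integrable focusing equation condense into a single soliton
\cite{JJ}. Our solutions are exceptions to this scenario.

We prove existence only. Unlike \cite{EK}, we obtain neither reducibility nor
linear stability, and the waves we start from may be unstable. For $V\ne0$ the
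general theorem has one extra hypothesis, which we have verified only for the
two families in Theorem~\ref{tB}.

\medskip
{\it A large T\"oplitz part.} We give each wave its own phase and its own space
variable. The linearized equation then becomes a matrix $D-T$ on a lattice. The
T\"oplitz part $T$ is essentially independent of $p$, and it is not small. The
diagonal part $D$ is large at most sites, but it stays bounded on clusters of
unbounded size. These clusters contain Fourier modes of both $u$ and $\bar u$, so
the eigenvalues are not monotone in the frequency. Thus a multi-scale analysis
has no perturbative first step.

\medskip
{\it Isolation.} Our substitute for smallness is arithmetic. Near a space
frequency $j$, two small entries of $D$ give an integer quadratic relation between
$j$ and $p$. The space spanned by the relations of height $\le H$ can increase
only a bounded number of times as $H$ grows. In a range where it does not
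increase, we show that all small entries in a large box lie in a much smaller
box (Lemma~\ref{iso}). Cartan's estimate then applies with little loss, however
large $T$ is. No classification of the resonances is needed.

\medskip
{\it Some references.} For $d\ge2$ and a convolution potential, small
quasi-periodic solutions were found by Bourgain \cite{B98,B05}, who developed the
method of Craig and Wayne \cite{CW}, and by Eliasson and Kuksin \cite{EK}. See
also \cite{YY}. For $V=0$, small solutions without external parameters are due to
Geng, Xu and You \cite{GXY}, Procesi and Procesi \cite{PP}, and Wang \cite{W}.
The use of generic wave vectors comes from these papers. After scaling, they
also give solutions of the type in Theorem~\ref{tB}(i) with $V=0$.

Berti and Bolle \cite{BB} allow a multiplicative potential, for an equation with
a small non-linearity and an external forcing whose frequency is the parameter.
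For the autonomous equation $(*)$ on $\T^2$, Bambusi, Guardia and Langella
\cite{BGL} recently proved growth of Sobolev norms. They point out that the
results known for convolution potentials have no analogue there.

Large KAM tori are known for small perturbations of integrable equations on the
circle \cite{K,BKM}, and for fluid equations with a fast external force
\cite{CMT,BFMT}. On $\R^d$, fast solitons collide almost elastically over finite
times \cite{AFS}, and there are multi-solitons which separate as $t\to+\infty$
\cite{MM,CL}. We know of no earlier construction of solitons which keep
colliding for all time in a non-integrable Schr\"odinger equation with $d\ge2$.

At long scales we follow the strategy of \cite[Ch.~19]{B05}: a large deviation
estimate in a frequency shift, Cartan's estimate for matrices, and elimination of
resonances along steep lines as in \cite{BG}. Lemma~\ref{high} uses positivity in
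the manner of \cite{BB}. We give full proofs, since the existing statements assume
a small non-linearity.

\medskip
{\it Description of the paper.} Part I introduces the lattice and local inverses
of $D-T$. Part II estimates the small divisors, at short scales in
Section~\ref{short} and at long scales in Section~\ref{long}. In Part III,
Section~\ref{skam} states the KAM theorem and deduces Theorems~\ref{tA} and
\ref{tB}, and Section~\ref{sproof} proves it. The Appendix contains two elementary
estimates.

\medskip
{\it Notations.} Throughout, $K$ is large and $p$ is $K$-generic. The constants in
$\lsim$ and $O(\cdot)$, and the threshold for $K$, may depend on all fixed data, but
never on $K$ or $p$. The exponents $C,C_i,A,A_0,\alpha,\alpha',\kappa,b$ depend only
on $d$ and $n$. We write $\|\cdot\|$ for $\ell^2$-norms and the corresponding
operator norms, and $|\cdot|_\infty$ for the supremum norm. $L_\Lambda$ is the
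restriction of a matrix $L$ to $\Lambda\times\Lambda$, and $P_\Lambda$ is the
coordinate projection. The standard basis of $\Z^n$ is $e_1,\dots,e_n$.

\bigskip\bigskip
\centerline{PART I. MATRICES ON THE LATTICE}

\section{The lattice}

\subsection{Sites and matrices}
Let $\Gamma_0=\Z^d$ if $V\neq0$, and $\Gamma_0=\{0\}$ if $V=0$. The lattice
$$\ZZ=\Z^n\times\Gamma_0\times\Gamma_1\times\dots\times\Gamma_n$$
has rank at most $d_*=n+(n+1)d$, and we give it the maximum norm. For
$\nu=(l,m_0,\dots,m_n)\in\ZZ$ put
\begin{gather*}
k(\nu)=(l,m_1,\dots,m_n),\qquad \ep(\nu)=\sum_a l_a,\qquad m=m_0+\dots+m_n,\\
J\nu=\sum_a l_ap_a+m,\qquad
\omega^0(\nu)=\sum_{a\ge1}\big(l_a|p_a|^2+2m_a\cdot p_a\big).
\end{gather*}
The parameter $\xi=(\mu,c_1,\dots,c_n)$ lies in
$\PP=\R^n\times\prod_{a\ge1}\R\Gamma_a$, and
$$\omega(\nu)=\omega^0(\nu)+\xi\cdot k(\nu).$$
We fix orthonormal coordinates on $\PP$. The coordinates of $k(\nu)\in\PP$ are
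written $k_i(\nu)$, $i\le n_*$. We also fix a bounded convex open set
$\OO\subset\PP\otimes\C$, and a cube $\Xi\subset\PP$ whose closure lies in $\OO$.

We identify a sequence $U$ on $\ZZ$ with the function
$$U(\vartheta,y_0,\dots,y_n)=\sum_\nu U(\nu)
e^{i(l\cdot\vartheta+m_0\cdot y_0+\dots+m_n\cdot y_n)},$$
and call it {\it real} if this function is real. The norms
$$\|U\|_\rho=\sum_\nu|U(\nu)|e^{\rho|\nu|^{1/2}}$$
are submultiplicative. Note that $\|\cdot\|_0$ is the $\ell^1$-norm.

A {\it site} is an element of $X=\{\nu:\ep(\nu)=\pm1\}$. Let
$\Lambda_\ell=\{\nu\in X:|\nu|\le\ell\}$ and $\nu_0=(e_1,0,\dots,0)$. A sequence $T$
defines the matrix $T(\nu-\nu')$ on $X$, which is Hermitian if $T$ is real. For
$\theta\in\C$ and $j\in\Z^d$ we consider
$$L(\theta,j)=D-T,\qquad
D(\nu)=\ep(\nu)\big(\theta+\omega(\nu)\big)-|j+J\nu|^2,$$
where $D$ is diagonal. We assume $\|T\|_1\le\Theta/8$ for a fixed constant
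$\Theta\ge8$. A site is {\it singular} if $|D(\nu)|\le\Theta$.

For a site $\nu$ put $\bar\nu=\nu-\ep(\nu)\nu_0$, so that $\ep(\bar\nu)=0$.
Translation by $\bar\nu$ identifies
\begin{equation}\label{shift}
L(\theta,j)\ \text{near}\ \nu\qquad\text{with}\qquad
L\big(\theta+\omega(\bar\nu),\,j+J\bar\nu\big)\ \text{near}\ \pm\nu_0 .
\end{equation}

\subsection{The resonant set}
If $P$ is a non-constant integer polynomial of degree $\le2$ and height
$\le K^\gamma/2$, then
\begin{equation}\label{gen}
|P(p)|>K^\gamma/2 .
\end{equation}
Otherwise $P-P(p)$ would contradict genericity.

Let $D^0(\nu)=\ep(\nu)\omega^0(\nu)-|J\nu|^2$; it is even in $\nu$. Let $\RR$ be the
set of sites such that, for some $a\ge1$, $l=\pm e_a$ and $m_{a'}=0$ for all
$a'\ne a$ (including $a'=0$).

\begin{Lem}\label{res}
If $\nu\in\RR$ and $l=\pm e_a$, then $D^0(\nu)=-|m_a|^2$. If $\nu\notin\RR$ and
$|\nu|\le K^{\gamma/3}$, then $|D^0(\nu)|>K^\gamma/2$.
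\end{Lem}

\begin{proof}
For $\ep(\nu)=1$ we have
$$D^0(\nu)=\sum l_a|p_a|^2-\Big|\sum l_ap_a\Big|^2
+2\sum(m_a-l_am)\cdot p_a-|m|^2 .$$
The quadratic part vanishes identically only if $l=e_a$ for some $a$. The linear
part then vanishes only if $\nu\in\RR$. Now use \eqref{gen}.
\end{proof}

\section{Good sites}

In this section $\theta$, $\xi$ and $T$ are real, and $L=L(\theta,j)$.

A site $\nu$ is {\it $N$-good} for $L$ if there is a sequence $g$ on $X$, supported
within distance $N$ of $\nu$, such that
\begin{equation}\label{good}
\|g\|_0\le e^N,\qquad\|Lg-\delta_\nu\|_0\le\tfrac14 .
\end{equation}
Otherwise it is {\it $N$-bad}. Goodness is preserved when $N$ increases. A
non-singular site is $0$-good, with $g=\delta_\nu/D(\nu)$. The pair $(\theta,j)$ is
called {\it $N$-bad} if $\nu_0$ or $-\nu_0$ is $N$-bad for $L(\theta,j)$.

If $g$ satisfies \eqref{good} and $\psi$ is bounded, then
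\begin{equation}\label{poisson}
\psi(\nu)=\langle L\psi,g\rangle+\langle\psi,\delta_\nu-Lg\rangle .
\end{equation}
We also put
$$\beta_\ell=\beta_\ell(\theta,j)=
\min\{\|L\psi\|:\ \|\psi\|=1,\ \operatorname{supp}\psi\subset\Lambda_\ell\}.$$
Thus $\beta_\ell^2$ is the least eigenvalue of $(L^2)_{\Lambda_\ell}$, and
$\beta_\ell\ge\|L_{\Lambda_\ell}^{-1}\|^{-1}$.

\begin{Lem}\label{count}
If a finite set $\Lambda$ has at most $q$ $N$-bad sites, then $(L^2)_\Lambda$ has at
most $q$ eigenvalues below $e^{-2N}/(4\#\Lambda)$.
\end{Lem}

\begin{proof}
If $\psi$ is supported on the good sites of $\Lambda$, then \eqref{poisson} gives
$|\psi|_\infty\le2e^N\|L\psi\|$. Apply the min-max principle.
\end{proof}

\begin{Lem}\label{decay}
Let $r\ge N^4$ be large. Assume that all sites within distance $r$ of $\nu$ are
$N$-good, and that $L\psi=0$ within distance $r+N$ of $\nu$. Then
$|\psi(\nu)|\le e^{-r^{1/4}}|\psi|_\infty$.
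\end{Lem}

\begin{proof}
Let $h=r^{2/3}$, and let $g$ belong to a site $\nu'$ with $|\nu'-\nu|\le r$. Beyond
distance $h$ from $\nu'$ we have $\delta_{\nu'}-Lg=Tg$. This part has $\ell^1$-norm at
most $\Theta e^{N-(h-N)^{1/2}}\le e^{-r^{1/3}/2}$. By \eqref{poisson},
$$|\psi(\nu')|\le\tfrac14\sup_{|\nu''-\nu'|\le h}|\psi(\nu'')|
+e^{-r^{1/3}/2}|\psi|_\infty .$$
Iterate this $\lfloor r^{1/3}\rfloor$ times.
\end{proof}

\begin{Lem}\label{cluster}
Let $\log K\le B\le\ell$ and $N+s+\log\ell\le B^{1/5}$. Let $\CC$ be a set of sites
whose $B$-neighborhood lies in $\Lambda_\ell$, and assume that all sites of this
neighborhood outside $\CC$ are $N$-good. If $\beta_\ell\ge e^{-s}$, then every
$\nu\in\CC$ is $2\ell$-good.
\end{Lem}

\begin{proof}
The functional $L\varphi\mapsto\varphi(\nu)$, for $\varphi$ supported in
$\Lambda_\ell$, has norm at most $e^s$. So there is a $\psi$ with $\|\psi\|\le e^s$ and
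$L\psi=\delta_\nu$ on $\Lambda_\ell$. Let $\chi$ be the indicator of the
$B/2$-neighborhood of $\CC$, and let $g=\chi\psi$. Then
$$Lg-\delta_\nu=(\chi T-T\chi)\psi .$$
The right side is made of terms $\pm T(\nu'-\nu'')\psi(\nu'')$ with
$\chi(\nu')\ne\chi(\nu'')$.

If $B/4\le\dist(\nu'',\CC)\le3B/4$, Lemma~\ref{decay} with $r=B/8$ gives
$|\psi(\nu'')|\le e^{s-(B/8)^{1/4}}$. Otherwise $|\nu'-\nu''|\ge B/4$, and we use the
decay of $T$. In each term one of the two sites lies in $\Lambda_\ell$. Hence
$\|Lg-\delta_\nu\|_0\lsim\ell^{d_*}e^{s-(B/8)^{1/4}}=o(1)$. Also
$\|g\|_0\le e^s\#\Lambda_\ell\le e^{2\ell}$.
\end{proof}

\begin{Lem}\label{high}
Let $|j|\ge K^2\ell$. Then all singular sites in $\Lambda_\ell$ have the same sign
$\ep$. Moreover there are $\#\Lambda_\ell$ real numbers $\varphi_i$ such that
$$\beta_\ell(\theta,j)\ge\tfrac12\min_i|\theta-\varphi_i|\qquad\text{for all }\theta\in\R.$$
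They are Lipschitz functions of the matrix $L(0,j)_{\Lambda_\ell}$, with an absolute
constant.
\end{Lem}

\begin{proof}
The matrix $\cA=-L(0,j)_{\Lambda_\ell}$ satisfies $\|\cA-|j|^2\|\lsim|j|^2/K$, and
so does $-D$ at $\theta=0$. Hence $\ep\theta>0$ at a singular site.

Regard $\ep$ as a diagonal matrix. Then
$$L(\theta,j)_{\Lambda_\ell}=\ep\theta-\cA
=\ep\cA^{-1/2}\big(\theta-\cA^{1/2}\ep\cA^{1/2}\big)\cA^{1/2}.$$
Take for $\varphi_i$ the ordered eigenvalues of the Hermitian matrix
$\cA^{1/2}\ep\cA^{1/2}$. For two such matrices
$\|\cA^{1/2}-\cA'^{1/2}\|\le\|\cA-\cA'\|/|j|$, which gives the Lipschitz bound.
\end{proof}

\bigskip\bigskip
\centerline{PART II. SMALL DIVISORS}
\bigskip

In this part $T=T(\xi)$ is real and is a Borel function of $\xi\in\Xi$. We make two
assumptions, which the iteration of Section~\ref{sproof} will supply.
\begin{itemize}
\item[(T1)] There is a holomorphic function $T_0$ on $\OO$ such that
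$\|T_0\|_1\le\Theta/8$, and $\|T-T_0\|_1\le\exp(-K^{\gamma/10})$ on $\Xi$. We write
$L_0=D-T_0$.
\item[(T2)] There are sets $\Xi(N)\subset\Xi$, decreasing in $N\ge\log K$. Each is a
union of cubes of a grid of side $\eta\ge\exp(-(\log N)^{O(1)})$. On each of these
cubes there is a polynomial $\tilde T(\xi)$ of degree $\le N^2$, with real values,
such that $\|T-\tilde T\|_1\le e^{-2N}$ and $\|\partial_\xi\tilde T\|_1\lsim1/\eta$.
\end{itemize}

\section{Short scales}\label{short}

\subsection{Isolation of the singular sites}
Let $q$ be the dimension of the space of polynomials of degree $\le2$ in
$(n+1)d$ variables. Put
$$C_1=2q+3,\qquad A=18(C_1d_*+3),\qquad A_0=20(q+2)A^{q+1}/\gamma .$$
In this section $(\log K)^2\le H_0\le K^{1/A_0}$.

\begin{Lem}\label{iso}
For each $j\in\Z^d$ there is an $H\in[H_0,H_0^{A^q}]$ with the following property.
Let $\theta\in\C$ and $\xi\in\OO$, and assume that $|D|\le H$ at $\nu_0$ or at $-\nu_0$.
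Then every site with $|\nu|\le H^{A/3}$ and $|D(\nu)|\le H$ satisfies
$|\nu|\le H^{C_1}$.
\end{Lem}

\begin{proof}
Let $\mathbf j,\mathbf p_1,\dots,\mathbf p_n$ be vector indeterminates. Let $W(H)$ be
the real span of the integer polynomials in $(\mathbf j,\mathbf p)$, of degree $\le2$
and height $\le H$, which vanish at $(j,p)$. These spaces increase with $H$ and have
dimension $<q$. Hence $W(H)=W(H^A)$ for some $H=H_0^{A^i}$ with $i<q$.

Let $\pi P$ be the sum of those monomials of $P$ which contain $\mathbf j$. We claim that
\begin{equation}\label{cramer}
\operatorname{height}(P)\lsim H^{q+1}\operatorname{height}(\pi P),\qquad P\in W(H).
\end{equation}
Choose a basis $P_i$ of $W(H)$ among the generating polynomials. If the $\pi P_i$ were
dependent, Cramer's rule would give a non-zero integer combination of the $P_i$, of
height $\lsim H^{q+1}\ll K^\gamma$, which does not contain $\mathbf j$. It would vanish
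at $p$, contrary to genericity. So the $\pi P_i$ are independent integer vectors, and
Cramer's rule gives \eqref{cramer}.

Now let $|D|\le H$ at $\nu'=\pm\nu_0$ and at $\nu$, where $|\nu|\le H^{A/3}$. In
$\ep(\nu)D(\nu)-\ep(\nu')D(\nu')$ the variable $\theta$ cancels. Therefore the integer
$$z=\omega^0(\nu-\nu')-\ep(\nu)|j+J\nu|^2+\ep(\nu')|j+J\nu'|^2$$
satisfies $|z|\lsim H+|\nu|$. Replace $(j,p)$ by $(\mathbf j,\mathbf p)$ on the right
side, and subtract $z$. We get an integer polynomial $P$ of height $\le H^A$ which
vanishes at $(j,p)$. Thus $P\in W(H)$.

The height of $\pi P$ is $\lsim y:=|l|+|m|$. With $\ep=\ep(\nu)$, the coefficients of
$|\mathbf p_a|^2$, of $\mathbf p_a$ and of $1$ in $P$ are
$$l_a-\ep l_a^2+O(1),\qquad2(m_a-\ep l_am),\qquad-\ep|m|^2-z .$$
Put $G=H^{q+1}$. By \eqref{cramer} we obtain, in turn,
$$|l|^2\lsim Gy,\qquad|\nu|\lsim|l||m|+Gy,\qquad|m|^2\lsim|l||m|+Gy .$$
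So $y^2\lsim Gy$, and $|\nu|\lsim G^2\ll H^{C_1}$.
\end{proof}

\subsection{A measure estimate}

\begin{Prop}\label{base}
For each $j\in\Z^d$ there are $\ell\le H_0^{A_0}/2$ and $s\in[2H_0,\ell]$ with the
following properties.
\begin{itemize}
\item[(i)] If $\xi\in\Xi$, $\theta\in\R$ and $(\theta,j)$ is $2\ell$-bad, then
$\beta_\ell(\theta,j)<e^{-s}$.
\item[(ii)] Fix $\tau>0$ independent of $K$. Let $\DD\subset\C$ be open and convex, of
diameter $\le1/\tau$. Let a real interval $\mathcal I$ and a point $z_0$ lie at
distance $\ge\tau$ from $\C\setminus\DD$. Let $z\mapsto(\theta(z),\xi(z))$ be affine
with real coefficients, and such that
$$|d\theta/dz|\le H_0^{1/2},\qquad\xi(\DD)\subset\OO,\qquad\xi(\mathcal I)\subset\Xi .$$
Assume that $\nu_0$ or $-\nu_0$ is singular for some $z\in\mathcal I$, and that
$\|(L_0)_{\Lambda_\ell}^{-1}\|\le K$ at $z_0$. Then
$$\Leb\{z\in\mathcal I:\beta_\ell<3e^{-s}\}<e^{-H_0}.$$
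\end{itemize}
\end{Prop}

\begin{proof}
Take $H$ from Lemma~\ref{iso}, and put $\ell=H^{A/3}$ and
$s=\ell^{1/6}=H^{C_1d_*+3}$. Note that $\ell\le K^{\gamma/20}$.

(i) One of $\pm\nu_0$ is singular, so all singular sites of $\Lambda_\ell$ lie in
$\CC=\Lambda_{H^{C_1}}$. Apply Lemma~\ref{cluster} with $B=\ell/2$ and $N=0$.

(ii) At one of $\pm\nu_0$ we have $|D|\le H$ for all $z\in\DD$. Let $Y$ be the set of
sites of $\Lambda_\ell$ at which $|D|\le H$ for some $z\in\DD$. By Lemma~\ref{iso},
$Y\subset\Lambda_{H^{C_1}}$. So $\#Y\lsim H^{C_1d_*}$, and $|D|\lsim H^{C_1}$ on $Y$ for
all $z$. On $\Lambda_\ell\setminus Y$ the matrix $L_0$ has an inverse of norm $\le1$.

By Lemma~\ref{cartan} with $B=K$, we have $\|(L_0)_{\Lambda_\ell}^{-1}\|\le e^{s/2}$
outside a set of measure $\lsim\exp(-cH^3/\log K)\ll e^{-H_0}$. Outside this set (T1)
gives $\beta_\ell\ge3e^{-s}$.
\end{proof}

\section{Long scales}\label{long}

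We use one arithmetic result \cite[Lemma 19.10]{B05}.
\begin{quote}
{\it There is a $C=C(d)$ such that, for all large $B$, $\Z^d$ has a partition into
sets of diameter $\le B^C$ with $|j-j'|+\big||j|^2-|j'|^2\big|>B$ whenever $j$ and
$j'$ lie in different sets.}
\end{quote}

\subsection{The inductive statement}
Let $\alpha=1/(24d_*)$. We shall choose $\alpha'<\alpha$ small, and then $C_2$ large.
Finally we put
$$\kappa=\min\big(\alpha'/7,\,1/(A_0C_2)\big),\qquad\delta(N)=e^{-N^\kappa}.$$
The scales $N$ are the powers of $2$ that are $\ge(\log K)^{2/\kappa}$. To $N$ and $j$
we attach numbers $\ell\le N$ and $s\in[2N^\kappa,N]$. For $N\le K^{C_2}$ they are
those of Proposition~\ref{base} with $H_0=N^\kappa$. For $N>K^{C_2}$ we put
$$(\ell,s)=\begin{cases}(N^\alpha,N^{\alpha'/6})&\text{if }|j|\ge K^2N^\alpha,\\
(N/2,N^{1/6})&\text{otherwise.}\end{cases}$$
Consider the following property of a parameter $\xi\in\Xi$.
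\begin{itemize}
\item[$(\mathrm L_N)$] If $(\theta,j)$ is $N$-bad, then $\beta_\ell(\theta,j)<e^{-s}$,
and $\beta_\ell(\theta',j)\ge3e^{-s}$ for some real $\theta'$ with
$|\theta'-\theta|\le\delta(N)$.
\end{itemize}
It implies that $\beta_\ell=2e^{-s}$ somewhere between $\theta$ and $\theta'$. So, for
each $j$, the bad $\theta$ lie within $\delta(N)$ of the $O(N^{d_*})$ real roots of the
monic polynomial
\begin{equation}\label{poly}
\theta\mapsto\det\big((L(\theta,j)^2)_{\Lambda_\ell}-4e^{-2s}\big).
\end{equation}

\begin{Lem}\label{start}
For $N\le K^{C_2}$, $(\mathrm L_N)$ holds for every $\xi\in\Xi$.
\end{Lem}

\begin{proof}
We have $2\ell\le N$. Apply Proposition~\ref{base} to the family $(\theta+z,\xi)$,
$|z|<10\Theta$, with $\mathcal I=[-1,1]$ and $z_0=i\Theta$. At $z_0$ all entries of $D$
have modulus $\ge\Theta$, so the inverse has norm $\le1$.
\end{proof}

\subsection{Elimination of resonances}
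Let $N>K^{C_2}$. Let $N_1$ be the first scale $\ge(\log N)^{2/\kappa}$, and $N_2$ the
first scale $\ge N_1^{2/\kappa}$. Both are bounded by powers of $\log N$, and
$$\delta(N_1)\le e^{-(\log N)^2},\qquad\delta(N_2)\le e^{-N_1^2}.$$
We impose three conditions on $\xi$.
\begin{itemize}
\item[(E1)] $|\omega(\nu)|>2\delta(N_1)$ for all $\nu\in\ZZ$ with $0<|k(\nu)|\le N$.
\item[(E2)] If $|j|<K^2N^\alpha$ and $(\theta,j)$ is $N_1$-bad, then every
$\nu\in\Lambda_N$ with $|k(\nu)|\ge N^\alpha$ is $N_1$-good for $L(\theta,j)$.
\item[(E3)] Every $\nu\in\Lambda_N$ with $|k(\nu)|\ge N^\alpha$ is $N_1$-good for $L(0,0)$.
\end{itemize}

\begin{Lem}\label{elim}
Let $E_N$ be the set of $\xi\in\Xi(N_1)$ which satisfy $(\mathrm L_{N_1})$ and violate
one of {\rm(E1)--(E3)}. Then $\Leb\,E_N\le N^{-\alpha/2}$.
\end{Lem}

\begin{proof}
The set $E_N$ is measurable, being a Boolean combination of projections of Borel
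sets. Put $\delta=\delta(N_1)$ and $R=N^{0.9\alpha}$. Condition (E1) fails on a set of
measure $\lsim N^{d_*}\delta$.

Fix a coordinate direction $i$ and a line in that direction. The cubes of (T2) cut it
into $O(1/\eta)=N^{o(1)}$ segments. Fix one segment, with coordinate $t$, and consider
only those $t$ which satisfy $(\mathrm L_{N_1})$. We claim:
\begin{quote}
Outside a set of $t$ of measure $\le(KN_1)^C/R$, and for every $j$, each $N_1$-bad
$\theta$ lies within $\delta$ of $\varphi(t)$, where $\varphi$ is one of at most
$(KN_1)^C$ $R$-Lipschitz functions attached to $j$.
\end{quote}
Let $\ell,s$ be attached to $N_1$ and $j$. Replacing $T$ by $\tilde T$ changes
$\beta_\ell$ by at most $e^{-2N_1}<e^{-s}$.

If $|j|\ge K^2N_1$, apply Lemma~\ref{high} to $D-\tilde T$. A bad $\theta$ is within
$4e^{-s}\le\delta$ of one of the $\varphi_i(t)$. These functions have Lipschitz constant
$\lsim N_1+1/\eta\ll R$, and no $t$ is removed.

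If $|j|<K^2N_1$, a bad $\theta$ is within $\delta$ of a real root of \eqref{poly}, formed
with $\tilde T$. This is a real polynomial in $(t,\theta)$. Its degree and its real roots
are bounded by $(KN_1)^C$. Lemma~\ref{curve}, summed over these $j$, proves the claim.

Suppose now that (E2) fails at a remaining $t$, for a site $\nu$ such that
$k_i(\bar\nu)$ is a coordinate of $k(\bar\nu)$ of largest modulus. By \eqref{shift},
$$|\omega(\bar\nu)+\varphi(t)-\tilde\varphi(t)|\le2\delta,$$
where $\varphi$ is attached to $j$ and $\tilde\varphi$ to $j+J\bar\nu$. If (E3) fails,
the same holds with $\varphi=0$. The function $t\mapsto\omega(\bar\nu)$ is affine, with
slope of modulus $\gsim N^\alpha\gg R$. So the inequality holds on a set of measure
$\lsim\delta$. There are at most $N^C$ choices of $j,\nu,\varphi,\tilde\varphi$.

Sum over the segments, integrate over the lines, and sum over $i$. This gives
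$$\Leb\,E_N\le K^CN^{o(1)}/R+N^C\delta\le N^{-\alpha/2},$$
if $C_2$ is large.
\end{proof}

\subsection{The inductive step}

\begin{Lem}\label{step}
Let $N>K^{C_2}$. Then $(\mathrm L_{N_1})$, $(\mathrm L_{N_2})$, {\rm(E1)} and {\rm(E2)}
imply $(\mathrm L_N)$.
\end{Lem}

\begin{proof}
Let $(\theta,j)$ be $N$-bad. Then it is also $N_1$-bad.

\smallskip
{\it Case I: $|j|\ge K^2N^\alpha$.} Put $B=N^{\alpha'}$; we may take $C_2$ so large that
$B\ge K$. Join two $N_1$-bad sites of $\Lambda_\ell$ if their distance is $\le B$. Let
$\CC$ be the component of a site $\pm\nu_0$ which is $N$-bad.

By Lemma~\ref{high}, all sites of $\CC$ have the same sign. So joined sites satisfy
$$|J\nu-J\nu'|+\big||j+J\nu|^2-|j+J\nu'|^2\big|\lsim K^2B\ll B^4 .$$
By the partition lemma, $J$ takes at most $B^C$ values on $\CC$.

Each value is taken $O(N_1^{d_*})$ times. Indeed, for a given value of $J$, the numbers
$\theta+\omega(\bar\nu)$ lie within $\delta(N_1)$ of the roots of one polynomial
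\eqref{poly}. If $\nu$ and $\nu'$ belong to the same root, then (E1) gives
$k(\nu)=k(\nu')$. Together with $J\nu=J\nu'$ this forces $\nu=\nu'$.

Thus $\#\CC\le B^{C_3}$ for some $C_3=C_3(d,n)$. We choose $\alpha'=\alpha/(C_3+2)$. Then
the $B$-neighborhood of $\CC$ lies in $\Lambda_\ell$, and Lemma~\ref{cluster} shows that
$\beta_\ell(\theta,j)<e^{-s}$. By Lemma~\ref{high}, the set of $\theta'$ with
$\beta_\ell<3e^{-s}$ has measure $\lsim\ell^{d_*}e^{-s}\ll\delta(N)$.

\smallskip
{\it Case II: $|j|<K^2N^\alpha$.} One of $\pm\nu_0$ is singular, so
$|\theta|\lsim K^4N^{2\alpha}$. Let $\nu\in\Lambda_N$ be $N_1$-bad. By (E2),
$|k(\nu)|<N^\alpha$. Since $\nu$ is singular, $|J\nu|\lsim K^2N^\alpha$, and hence
$|m_0|\lsim K^2N^\alpha$. So all these sites lie in $\CC=\Lambda_{N^{2\alpha}}$.
Lemma~\ref{cluster} with $B=N/4$ gives $\beta_\ell(\theta,j)<e^{-s}$.

To find $\theta'$, put $\varrho=e^{-3N_1}$ and consider
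$$\cA(z)=\big(L(\theta+\varrho z,j)^2\big)_{\Lambda_\ell},\qquad|z|<1 .$$
We have $\|\cA(z)\|\le N^C$ and $\|\cA(z)-\cA(0)\|\le N^C\varrho$. Let $Y$ be the
spectral subspace of $\cA(0)$ for the eigenvalues below $e^{-2N_1}/(4\#\Lambda_\ell)$. By
Lemma~\ref{count}, $\dim Y\lsim N^{1/12}$. For all $z$, the block of $\cA(z)$ on $Y^\perp$
has an inverse of norm $\le e^{3N_1}$.

By $(\mathrm L_{N_2})$ and \eqref{shift}, the set of $\theta'$ for which $\Lambda_\ell$
contains an $N_2$-bad site has measure $\le N^C\delta(N_2)\ll\varrho$. So there is a real
$z_0$, $|z_0|\le\frac12$, at which all sites of $\Lambda_\ell$ are $N_2$-good. By
Lemma~\ref{count}, $\|\cA(z_0)^{-1}\|\le e^{3N_2}$.

Lemma~\ref{cartan} with $B=e^{3N_2}$ now gives $\|\cA(z)^{-1}\|\le e^s$ on
$[-\frac12,\frac12]$, outside a set of measure $\lsim\exp(-cN^{1/12}/N_2)$. This measure
is $\ll\delta(N)$, and $\delta(N)\ll\varrho$. So there is a $\theta'$ within $\delta(N)$ of
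$\theta$ with $\beta_\ell(\theta',j)\ge e^{-s/2}$.
\end{proof}

\begin{Prop}\label{far}
There are an exponent $b$ and a set $E\subset\Xi$, $\Leb\,E\le K^{-2}$, with the
following properties. If $|k(\nu)|\ge K^{C_2}$ and
$\xi\in\Xi\big((\log|k(\nu)|)^b\big)\setminus E$, then the site $\nu$ is
$(\log|k(\nu)|)^b$-good for $L(0,0)$. If $\xi\in\bigcap_N\Xi(N)\setminus E$, then
$\omega(\nu)\ne0$ for all $\nu\in\ZZ$ with $k(\nu)\ne0$.
\end{Prop}

\begin{proof}
Let $E=\bigcup E_N$; its measure is $\le K^{-2}$ if $C_2$ is large. By
Lemmas~\ref{start}--\ref{step} and induction, every $\xi\in\Xi(N_1)\setminus E$ satisfies
$(\mathrm L_N)$ and (E1)--(E3) at the scale $N$. This proves the last statement.

A singular site of $L(0,0)$ has $|J\nu|^2\lsim K^2|k(\nu)|$, so
\begin{equation}\label{size}
|\nu|\lsim K|k(\nu)| .
\end{equation}
Apply (E3) at the scale $N\in[|k(\nu)|^2,2|k(\nu)|^2)$, and take any $b\ge3/\kappa$.
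\end{proof}

\bigskip\bigskip
\centerline{PART III. KAM}

\section{A KAM theorem}\label{skam}

\subsection{Statement of the theorem}
Let $f$ be a real polynomial, and consider
\begin{equation}\label{nls}
i\dot u+\Delta u=V(x)u+f(|u|^2)u .
\end{equation}
From now on $D$ and $L$ are taken at $(\theta,j)=(0,0)$, unless stated otherwise. For $U$
supported in $X$, let $U^\pm$ be its parts on $\ep=\pm1$, and put
$$F(U)=DU-\big(V(y_0)+f(U^+U^-)\big)U .$$
If $U$ is real, then $U^-=\overline{U^+}$. If moreover $F(U)=0$, then \eqref{nls} is solved
by $u=U^+(\vartheta,y)$, evaluated at
\begin{equation}\label{hull}
\vartheta_a=p_a\cdot x-(|p_a|^2+\mu_a)t,\qquad y_0=x,\qquad y_a=x-(2p_a+c_a)t .
\end{equation}
Indeed, this substitution turns the mode $\nu$ into $e^{i(J\nu\cdot x-\omega(\nu)t)}$.
The derivative of $F$ at $U$ is $L=D-T[U]$, where
$$T[U]=V+f(U^+U^-)+f'(U^+U^-)\big(U^+U^-+(U^+)^2+(U^-)^2\big).$$
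The equation is invariant under translations of $\vartheta,y_1,\dots,y_n$. Their
generators are $(\partial_iU)(\nu)=\sqrt{-1}\,k_i(\nu)U(\nu)$, $i\le n_*$.

\medskip
{\it The averaged equation.} This is
$$P_\RR F(U)=0,\qquad\operatorname{supp}U\subset\RR .$$
By Lemma~\ref{res} it does not depend on $p$. Let $U_*$ be a real analytic solution for a
real parameter $\xi_*$. We call it {\it non-degenerate} if the $\partial_iU_*$ form a basis
of $\ker L_\RR$.

In that case let $\chi_i=P_{\Lambda_R}\partial_iU_*$, with $R$ a large constant, and put
$$\Pi=\sum_i\langle\,\cdot\,,\chi_i\rangle\chi_i,\qquad
F^\sharp(U)=F(U)+\Pi(U-U_*),\qquad L^\sharp=L+\Pi .$$
Since $|D|\to\infty$ on $\RR$, the operator $L^\sharp_\RR$ has compact resolvent in the
norm $\|\cdot\|_3$. It is injective for $R=\infty$, hence invertible for large $R$. For
large $R$ the matrix $\langle\chi_i,\partial_{i'}U_*\rangle$ is also invertible.

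By the implicit function theorem there are a bounded convex complex neighborhood $\OO$ of
$\xi_*$ and a holomorphic branch $U^\circ(\xi)$ through $U_*$, supported in $\RR$ and real
for real $\xi$, such that on $\OO$
\begin{equation}\label{branch}
P_\RR F^\sharp(U^\circ)=0,\qquad\|U^\circ\|_3\lsim1,\qquad
\|(L^\sharp_\RR)^{-1}\|_{3\to3}\lsim1 .
\end{equation}
We fix any $\OO$ with these properties; it need not be small. Put
$L^\circ=D-T[U^\circ]$.

The term $\Pi$ is removed at the end by the usual variational argument.

\begin{Lem}\label{noether}
Let $\xi$ and $U$ be real, with $\|U-U_*\|_1$ small. If $F^\sharp(U)=0$, then $F(U)=0$. The
same holds for the averaged equation.
\end{Lem}

\begin{proof}
We have $\langle F(U),\partial_iU\rangle=0$. The term with $D$ vanishes because $D$ is
even. The other term is the mean value of $-(V+f(|U^+|^2))\,\partial_i|U^+|^2$, which is a
derivative since $\partial_iV=0$. Hence
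$\sum_{i'}\langle U-U_*,\chi_{i'}\rangle\langle\chi_{i'},\partial_iU\rangle=0$ for all $i$,
and so $\Pi(U-U_*)=0$. For the averaged equation, note that $\partial_iU$ is supported in
$\RR$.
\end{proof}

{\it Slow boxes.} The variable $y_0$ carries no frequency. So for $V\ne0$ there are distant
sites at which $D$ depends only weakly on $\xi$. Put $K'=\exp\sqrt{\log K}$. A {\it slow
box} is a set $\Lambda=\bar\nu+\Lambda_\ell$ with
$$\ep(\bar\nu)=0,\qquad\ell\le K',\qquad|k(\bar\nu)|\le K',\qquad|\bar\nu|\ge K^{\gamma/4}.$$
We ask that each slow box be invertible at some complex parameter.
\begin{itemize}
\item[(S)] There is a $\tau>0$ such that, for large $K$, generic $p$ and each slow box
$\Lambda$, some unit vector $v\in\PP$ has the following property. For every real $\xi$ with
$|\xi-\xi_*|<\tau$, the line $\xi+\C v$ contains a point, at distance $\ge\tau$ from the
complement of $\OO$, where $\|(L^\circ_\Lambda)^{-1}\|\le K^{\gamma/2}$.
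\end{itemize}
For $V=0$ there are no slow boxes, and (S) is empty.

\begin{Thm}\label{kam}
Let $U_*$ be a non-degenerate solution of the averaged equation, and assume {\rm(S)}. Let
$\Xi$ be a sufficiently small cube centered at $\xi_*$. Then, for large $K$ and $K$-generic
$p$, the following holds for all $\xi\in\Xi$ outside a set of measure $\le1/K$. There is a
real $U$ with
$$F(U)=0,\qquad\|U-U^\circ(\xi)\|_1\lsim K^{-\gamma},$$
and $\omega(\nu)\ne0$ whenever $k(\nu)\ne0$.
\end{Thm}

\subsection{Proof of Theorem~\ref{tA}}\label{ssA}
Let $f(|u|^2)=\sigma|u|^2$. A real $U$ supported in $\RR$ has the form
$U^+=\sum e^{i\vartheta_a}Q_a(y_a)$. For any $V$ of mean zero, the averaged equation reads
$$\Big(\mu_a-2\sigma\sum_{b\ne a}I_b\Big)Q_a-ic_a\cdot\nabla Q_a+\Delta Q_a
=\sigma|Q_a|^2Q_a .$$
So its solutions are the families of waves in \eqref{sum}.

Let $\mathcal L_a$ be the linearization of \eqref{wave} at $Q_a$, and let a prime denote
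$\partial/\partial\Omega_a$. Then $\mathcal L_aQ_a'=-Q_a$. A real element $(h_a)$ of
$\ker L_\RR$ satisfies
$$\mathcal L_ah_a=-t_aQ_a,\qquad t_a=-2\sigma\sum_{b\ne a}2\Re\langle Q_b,h_b\rangle .$$
So $h_a=t_aQ_a'$ modulo $\ker\mathcal L_a$. This kernel is orthogonal to $Q_a$ for the real
scalar product. Hence $t_a+2\sigma\sum_{b\ne a}I_b't_b=0$, and \eqref{twist} gives $t=0$.
Thus $U_*$ is non-degenerate.

By \eqref{twist}, $(\Omega,c)\mapsto\xi$ is a local diffeomorphism. Theorem~\ref{kam} and
\eqref{hull} now give $u$, the estimates, and the independence of the frequencies.

Translating $\vartheta,y_1,\dots,y_n$ gives a map from an $n_*$-torus into $L^2(\T^d)$,
whose image is the closure of the orbit. It is $O(K^{-\gamma})$-close in $C^1$ to the
corresponding map for $u^\circ$. By \eqref{gen}, $|p_a-p_b|^2>K^\gamma/2$ for $a\ne b$, so
tangent vectors belonging to different waves are almost orthogonal. Hence both maps are
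immersions. \qed

\smallskip
For Theorem~\ref{tB} it remains to check non-degeneracy, \eqref{twist} and (S). In both
cases we use the following lemma.

\begin{Lem}\label{slow}
If $\nu$ lies in a slow box and $|D^0(\nu)|\le K^{\gamma/4}$, then
$|J\nu-\ep(\nu)p_a|>K^{\gamma/4}$ for all $a$.
\end{Lem}

\begin{proof}
We may take $\ep(\nu)=1$. Suppose that $J\nu=p_a+m'$ with $|m'|\le K^{\gamma/4}$. Then
$D^0(\nu)=\omega^0(\nu)-|p_a+m'|^2$ is the value at $p$ of a polynomial of height
$\lsim K^{\gamma/2}$. By \eqref{gen} this polynomial is constant. So $l=e_a$, $m_a=m'$, and
$m_b=0$ for the other $b\ge1$. Then $m_0=0$ and $|\nu|\le2K'$, which is impossible in a
slow box.
\end{proof}

\subsection{Plane waves: proof of Theorem~\ref{tB}(i)}
The linearization of \eqref{wave} is $h\mapsto-\sigma I(h+\bar h)$, so plane waves are
non-degenerate. We have $\mu_a=\sigma(2\sum_bI_b-I_a)$, and the determinant \eqref{twist} is
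$\pm(2n-1)$. We use $I=(I_a)$ as a linear coordinate in place of $\xi$. The branch
$$U^\circ=\sum_a\sqrt{I_a}\,(e^{i\vartheta_a}+e^{-i\vartheta_a})$$
satisfies \eqref{branch} on $\OO=\{\Re I_a>I_a^*/2,\ |I_a|<R'\}$, for any large $R'$. Indeed,
$L_\RR$ is invertible on even sequences and vanishes on odd ones, and the opposite holds for
$\Pi$.

Sites are now pairs $(l,m_0)$, and
$$L^\circ=D^0-V-\sigma B(I).$$
The diagonal entries of $B(I)$ are $\ep(\nu)\,l\cdot I$. Its other entries are
$2\sqrt{I_a}\sqrt{I_b}$ for the steps $(\pm e_a\pm e_b,0)$, $a\neq b$, and $I_a$ for the steps
$(\pm2e_a,0)$. The matrix $V$ acts within each {\it layer} $l=\mathrm{const}$.

Let $\Lambda$ be a slow box and $S=\{\nu\in\Lambda:|D^0(\nu)|\le K^{\gamma/4}\}$. On
$\Lambda\setminus S$ we have $|D|\ge K^{\gamma/4}/2$. By the Schur complement formula it is
enough to find a point where $\|(L^\circ_S)^{-1}\|\le K^{o(1)}$.

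\smallskip
{\it 1. $B_S$ has $O(1)$ off-diagonal entries.} Let $\nu,\nu-\zeta\in S$, where $\zeta$ is one
of the steps. If $\zeta=2e_a$, then
$$D^0(\nu)+D^0(\nu-\zeta)=-2|J\nu-p_a|^2,$$
which contradicts Lemma~\ref{slow}. So these steps do not occur.

For the other steps, suppose that also $\nu+\nu',\,\nu+\nu'-\zeta\in S$, where
$\nu'=(l',m')$ and $\ep(\nu')=0$. We combine the four values of $D^0$.

If $\zeta=e_a-e_b$, we get $J\nu'\cdot(p_a-p_b)=O(K^{\gamma/4})$. By \eqref{gen}, $\nu'=0$.

If $\zeta=e_a+e_b$, we get $\omega^0(\nu')-J\nu'\cdot(p_a+p_b)=O(K^{\gamma/4})$. By
\eqref{gen}, $m'=0$ and $l'=t(e_a-e_b)$ for an integer $t$. Now
$D^0(\nu+\nu')+D^0(\nu+\nu'-\zeta)$ is a quadratic polynomial in $t$, with leading
coefficient $-2|p_a-p_b|^2<-K^\gamma$. It is $O(K^{\gamma/4})$ for at most two integers $t$.

So the set $Y\subset S$ of endpoints of off-diagonal entries has cardinality bounded in terms
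of $n$.

\smallskip
{\it 2. Choice of the direction.} Let $G=\operatorname{diag}(|l|^{1/2})$ on $Y$. For
$v\in[1,2]^n$ put $\tilde B(v)=G^{-1}B(v)_YG^{-1}$. As $K$, $p$ and $\Lambda$ vary, these
matrix functions of $v$ form a precompact family.

No principal minor of a limit function vanishes identically. Indeed, the sites with
$|l|\to\infty$ decouple in the limit, and each contributes a non-zero linear form. For the
remaining sites, a principal minor of $B(v)$ is an integer polynomial in the $\sqrt{v_a}$.
Modulo $2$ it equals the product of the forms $l\cdot v$. This product is non-zero modulo $2$,
because $\sum l_a=\pm1$.

Hence there is a $c=c(n)>0$ such that, on a set of $v$ of measure $\ge c$, all principal minors
of $\tilde B(v)$ have modulus $\ge c$. In this set choose $v$ such that, in addition,
$|l\cdot v|\gsim1$ for the layers meeting $Y$, and $|l\cdot v|\ge(K')^{-n-1}$ for
$0<|l|\le2K'$.

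\smallskip
{\it 3. Choice of the point.} Let $I$ be real and close to $I^*$, and let $z=ir$ with $r$
large. Then
$$\big(D^0-\sigma B(I+zv)\big)_Y=zG\big(D'/z-\sigma\tilde B(v)+O(1/r)\big)G,$$
where $D'$ is a real diagonal matrix which does not depend on $r$.

Fix a small $c'>0$ and a large $r_0$. Among the numbers $r=r_0(c')^{-2i}$, $0\le i\le\#Y$,
there is one for which no entry of $D'$ has modulus in $(c'r,r/c')$. Split $Y$ into the sites
where $|D'|\le c'r$ and those where $|D'|\ge r/c'$. By Step~2 and the Schur complement formula,
the middle factor has an inverse bounded in terms of $n$. So the whole matrix has an inverse of
norm $O(1/r)$.

Let $S'$ be the union of the layers of $S$ that meet $Y$. The matrix $D^0-\sigma B(I+zv)$ is
diagonal on $S'\setminus Y$, with entries of modulus $\gsim r$. So for $r_0\gg\|V\|_0$ the
inverse of $L^\circ_{S'}$ has norm $\le1$.

Each other layer of $S$ is invariant under $L^\circ_S$. There $L^\circ_S$ is a Hermitian matrix
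plus the scalar $\pm ir\,l\cdot v$, so its inverse has norm $\le(K')^{n+1}=K^{o(1)}$. Finally,
$r$ is bounded independently of $K$. Choosing $R'$ large, and normalizing $v$, we obtain (S).
\qed

\subsection{Solitons: proof of Theorem~\ref{tB}(ii)}
Let $d\le3$. Let $\phi$ be the positive, radial, exponentially decaying solution of
$\Delta\phi-\phi+\phi^3=0$ on $\R^d$. By \cite{We,Kw}, the kernel of $-\Delta+1-3\phi^2$ is
spanned by the partial derivatives of $\phi$, and the kernel of $-\Delta+1-\phi^2$ is spanned
by $\phi$. Put $\T_\lambda=\R^d/2\pi\lambda\Z^d$.

\begin{Lem}\label{sol}
For large $\lambda$ there is a real, even, non-degenerate wave
$Q_\lambda(x)=\lambda q_\lambda(\lambda x)$ with $\Omega=-\lambda^2$, $c=0$ and $\Gamma=\Z^d$,
such that $q_\lambda-\phi\to0$ in $H^2([-\pi\lambda,\pi\lambda]^d)$. Moreover
$\partial_\Omega Q_\lambda(x)=\lambda^{-1}\tilde q_\lambda(\lambda x)$, where $\tilde q_\lambda$
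is real, even and bounded in $H^2(\T_\lambda)$.
\end{Lem}

\begin{proof}
Cut off $\phi$ smoothly at radius $\lambda$, to get an even function $\phi_\lambda$ on
$\T_\lambda$. Put $\mathcal L_+=-\Delta+1-3\phi_\lambda^2$ and
$\mathcal L_-=-\Delta+1-\phi_\lambda^2$. Uniformly in large $\lambda$,
$$\|h\|_{H^2}\lsim\|\mathcal L_\pm h\|_{L^2}$$
for $h$ orthogonal to $\nabla\phi_\lambda$, respectively to $\phi_\lambda$. Otherwise take a
sequence with $\|h\|_{H^2}=1$ and $\mathcal L_\pm h\to0$. Any local weak limit lies in the
kernel on $\R^d$ and is orthogonal to it, so it is zero. Then $\phi_\lambda^2h\to0$ in $L^2$,
and hence $h\to0$ in $H^2$, a contradiction.

So $\mathcal L_+$ is uniformly invertible on even functions. Since $H^2(\T_\lambda)$ is an
algebra, uniformly in $\lambda$, the contraction principle gives $q_\lambda$. The inequalities
above persist when $\phi_\lambda$ is replaced by $q_\lambda$ in $\mathcal L_\pm$. So the two
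kernels have dimensions at most $d$ and $1$, and they are spanned by $\nabla q_\lambda$ and
$q_\lambda$. Finally $\tilde q_\lambda=\mathcal L_+^{-1}q_\lambda$.
\end{proof}

Write $Q_a=Q_{\lambda_a}$. Until $\lambda$ is fixed, the constants below depend only on $n$ and
$d$. By the lemma $I_a'=O(\lambda^{-d})$, so \eqref{twist} holds for large $\lambda$.

Call a subset of $\Z^d$ {\it thin} if, for some coordinate axis, it meets each line parallel to
that axis at most once. The sum of $(1+|m|/\lambda)^{-4}$ is $\lsim\lambda^d$ over $\Z^d$, and
$\lsim\lambda^{d-1}$ over a thin set. So the $H^2$-bounds and the Cauchy--Schwarz inequality
give
\begin{equation}\label{thin}
\sum_{m\in\Z^d}|\hat Q_b(m)|\lsim\lambda,\qquad
\sum_{m\in Y}|\hat Q'_a(m)|\lsim\lambda^{-3/2}\quad\text{for thin }Y.
\end{equation}

Let $v$ be the direction in which all $\mu_a$ increase at unit rate and the $c_a$ are fixed. A
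dot denotes the derivative along $v$. Then $\dot D=1$ at every site. At $\xi_*$ we have
$$(\dot U^\circ)^+=\sum_at_aQ_a'(y_a)e^{i\vartheta_a},\qquad
t_a+2\sigma\sum_{b\ne a}I_b't_b=1 .$$
Indeed, this solves the differentiated averaged equation, and it is annihilated by $\Pi$,
since it is an even sequence and the $\chi_i$ are odd. So $\dot T$, the derivative of
$T[U^\circ]$, is a combination with bounded coefficients of the functions
$e^{i(\pm\vartheta_a\pm\vartheta_b)}Q_a'(y_a)Q_b(y_b)$.

Let $\Lambda$ be a slow box and $S=\{\nu\in\Lambda:|D^0(\nu)|\le K^{\gamma/8}\}$. Fix all
components of a site except $m_a$, where $a\ge1$. The values of $m_a$ which give a site of $S$
form a thin set. To see this, take one such site $\nu$. Adding $m'$ to $m_a$ changes $D^0$ by
$$-2m'\cdot\big(J\nu-\ep(\nu)p_a\big)-|m'|^2 .$$
By Lemma~\ref{slow}, one partial derivative of this function has modulus $\gsim K^{\gamma/4}$
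throughout the region $|m'|\lsim K'$. So each line in that direction has at most one point with
$|D^0|\le K^{\gamma/8}$.

Translates of thin sets are thin. So by \eqref{thin} all row sums of the Hermitian matrix
$\dot T_S$ are $\lsim\lambda^{-1/2}$, also for the terms with $a=b$. We fix $\lambda$ so large
that $\|\dot T_S\|\le\frac14$ at $\xi_*$. Then $\|\dot T_S\|\le\frac12$ in a neighborhood of
$\xi_*$ which does not depend on $K$.

For real $\xi$ in this neighborhood, and a small fixed $r>0$,
$$L^\circ_S(\xi+irv)=L^\circ_S(\xi)+ir(1-\dot T_S)+O(r^2).$$
This matrix has imaginary part $\ge r/4$, so its inverse has norm $\le4/r$. On
$\Lambda\setminus S$ we have $|D|\ge K^{\gamma/8}/2$, and the Schur complement formula gives
(S). \qed

\section{Proof of Theorem~\ref{kam}}\label{sproof}

Let $\eta_0$ be the side of $\Xi$. We take it so small that $\OO$ contains the polydisc of
radius $3\eta_0$ about $\xi_*$, that (S) applies on $\Xi$, and that Lemma~\ref{noether} applies
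near $U^\circ(\Xi)$. We choose $\Theta$ so large that $\Theta/8$ bounds the $\ell^1$-operator
norm of $\Pi$, and bounds $\|T[U]\|_1$ whenever $\|U-U^\circ\|_1\le1$. We enlarge the exponent
of Proposition~\ref{far} so that $b\ge3A_0(2A_0+1)$. Put
$$M_r=2^rK^{\gamma/3},\qquad\varepsilon_r=\exp(-M_r^{1/3}),\qquad\rho_r=1+\frac1{r+1}.$$

\subsection{The first approximation}
Let $Y=\RR\cup\Lambda_{M_0}$ and $\xi\in\OO$. By Lemma~\ref{res}, $|D|\ge K^\gamma/3$ on
$Y\setminus\RR$. By \eqref{branch} and the Schur complement formula, $L^\sharp_Y$ at $U^\circ$
has a bounded inverse in the norm $\|\cdot\|_3$. On sequences supported outside $\RR$ this
inverse is $O(K^{-\gamma})$.

The sequence $P_YF^\sharp(U^\circ)$ is bounded and is supported outside $\RR$. So the
contraction principle gives a $U_0$ supported in $Y$, holomorphic on $\OO$ and real for real
$\xi$, such that
$$P_YF^\sharp(U_0)=0,\qquad\|U_0-U^\circ\|_3\lsim K^{-\gamma}.$$
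The remainder $F^\sharp(U_0)$ is bounded in $\|\cdot\|_3$ and is supported in $|\nu|>M_0$. Hence
$\|F^\sharp(U_0)\|_2\le\varepsilon_0$.

\subsection{The iteration}
We define sets $\Xi=\Xi_0\supset\Xi_1\supset\cdots$, where $\Xi_r$ is a union of half-open
dyadic subcubes of $\Xi$ of side $\eta_r$. For each cube of $\Xi_r$ we define a function $U_r$,
holomorphic on the polydisc of radius $2\eta_r$ about its center and real for real $\xi$. It
will satisfy
\begin{equation}\label{iter}
\|F^\sharp(U_r)\|_{\rho_r}\le\varepsilon_r,\qquad
\|U_r-U_{r-1}\|_{\rho_r}\le\varepsilon_{r-1}^{1/2}.
\end{equation}

Suppose this is done for $r$. Put $M=M_{r+1}$ and $N=(\log M)^b$. Choose $\eta_{r+1}/\eta_r$ to
be a power of $2$ in $[e^{-4N},e^{-3N}]$. A cube of side $\eta_{r+1}$ in $\Xi_r$ is kept if it
contains a point $\xi_0$ with the following property.
\begin{itemize}
\item[(G)] For each $\nu\in\Lambda_M$ there is a $g_\nu$, supported within distance $N$ of
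$\nu$, with $\|g_\nu\|_0\le e^N$ and $\|L^\sharp g_\nu-\delta_\nu\|_0\le\frac13$. Here
$L^\sharp$ is taken at $\xi_0$ and $U_r(\xi_0)$.
\end{itemize}
We now construct $U_{r+1}$ for such a cube. We may assume that $g_{-\nu}$ is the complex
conjugate function of $g_\nu$. Then $Gh=\sum_{\nu\in\Lambda_M}h(\nu)g_\nu$ maps real sequences
to real sequences.

Let $\rho'=(\rho_r+\rho_{r+1})/2$, so that $\rho_r-\rho'\ge1/N$. We use the norm
$$[U]=\sum_\nu|U(\nu)|e^{w(\nu)},\qquad
w(\nu)=\min\big(|\nu|/N^5,\ \rho'|\nu|^{1/2}\big).$$
The weight $w$ is subadditive, so this norm is submultiplicative. Also
$[U]\le\|U\|_{\rho'}\le e^{N^5}[U]$ and $[Gh]\le e^{N+1}[h]$.

Consider the column $L^\sharp g_\nu-\delta_\nu$ with the weight $e^{w(\cdot-\nu)}$. Within
distance $N^5/10$ of $\nu$ it contributes at most $e^{1/10}/3$. Beyond this distance it equals
$-Tg_\nu$, and it contributes
$$\lsim\exp\big(2N-(\rho_r-\rho')(N^5/20)^{1/2}\big)=o(1).$$
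When $\xi_0$ is replaced by another point of the new polydisc, Cauchy's estimate shows that
$L^\sharp G$ changes by $O(Me^N\eta_{r+1}/\eta_r)=o(1)$. So on this polydisc
$$[L^\sharp Gh-h]\le\tfrac12[h].$$

Since $e^{2N}\varepsilon_r=o(1)$, the map $h\mapsto h-P_{\Lambda_M}F^\sharp(U_r+Gh)$ is a
$\frac34$-contraction of the ball $[h]\le4\varepsilon_r$. Let $h$ be its fixed point, and put
$U_{r+1}=U_r+Gh$. This function is holomorphic, and real for real $\xi$.

The remainder $F^\sharp(U_{r+1})$ is supported in $|\nu|>M$, and
$[F^\sharp(U_{r+1})]\lsim\varepsilon_r$. Therefore
\begin{gather*}
\|F^\sharp(U_{r+1})\|_{\rho_{r+1}}\le\exp(N^5-M^{1/2}/N)\le\varepsilon_{r+1},\\
\|Gh\|_{\rho_{r+1}}\le e^{2N^5}\varepsilon_r\le\varepsilon_r^{1/2}.
\end{gather*}
This is \eqref{iter} for $r+1$.

\subsection{The set of parameters}
For $\xi\in\Xi$ let $U(\xi)$ be the last of the $U_r(\xi)$, or their limit if $\xi$ lies in all
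the $\Xi_r$. Put $T=T[U]$ and $T_0=T[U_0]$. By \eqref{iter},
\begin{equation}\label{close}
\|T-T[U_r]\|_1\lsim\varepsilon_r^{1/2}\qquad\text{on }\Xi_r .
\end{equation}
This gives (T1).

For (T2), let $\Xi(N)=\Xi_r$, where $r$ is the least index with $M_r\ge N^4$. Let $\tilde T$ be
the Taylor polynomial of degree $\lfloor N^2\rfloor$ of $T[U_r]$ at the center of each cube.
Either $r=0$, or $M_r\le2N^4$ and $\log(1/\eta_r)\le(\log M_r)^{b+2}$. So (T2) holds, and Part II
applies to $T$.

We now show that the sites are good for $L^\sharp=D-T+\Pi$. Non-singular sites are $0$-good. We
divide the singular ones into four classes. Put $k_*=(\log K)^{2A_0+1}$.

\smallskip
{\it 1. $|\nu|\le M_0$.} By Lemma~\ref{res}, $\nu\in\RR$ and $|\nu|\lsim1$. The sequence
$g=(L^\sharp_Y)^{-1}\delta_\nu$, formed at $U^\circ$, satisfies $\|g\|_3+\|Dg\|_3\lsim1$.
Truncating it at distance $\log K$ from $\nu$ shows that $\nu$ is $\log K$-good, for every
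$\xi\in\Xi$.

\smallskip
In the other classes $|\nu|>M_0$, and $\Pi$ annihilates the sequences $g$ that we obtain. So we
may work with $L$. In classes 2 and 3 we use Proposition~\ref{base} with
$(\theta,j)=(\omega(\bar\nu),J\bar\nu)$.

\smallskip
{\it 2. $|k(\nu)|\le k_*$.} Take $H_0=k_*^3$. Then $\bar\nu+\Lambda_\ell$ is a slow box; let $v$
be given by (S). Consider a line $\xi(z)=\xi+zv$ through a point $\xi\in\Xi$ at which $\nu$ is
singular. Put
$$\DD=\{z:\xi(z)\in\OO\},\qquad\mathcal I=\{z\in\R:\xi(z)\in\Xi\}.$$
We have $|d\theta/dz|\lsim k_*\ll H_0^{1/2}$. Since $\|L_0-L^\circ\|\lsim K^{-\gamma}$, condition
(S) provides the point $z_0$. By Proposition~\ref{base} and Fubini's theorem, $\nu$ is
$(\log K)^b$-good outside a set of $\xi$ of measure $\lsim e^{-(\log K)^2}$.

\smallskip
{\it 3. $k_*<|k(\nu)|<K^{C_2}$.} Take $H_0=(\log K)^2$, so that $\ell\ll k_*$. Let $v$ be the
multiple of $k(\bar\nu)$ with $v\cdot k(\bar\nu)=1$. On a line $\xi+zv$ we have $d\theta/dz=1$,
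and every entry of $\ep D$ on $\bar\nu+\Lambda_\ell$ has slope $1+o(1)$.

If $\nu$ is singular at $z=0$, it can be singular only for $|z|\le4\Theta$. We take
$\DD=\{|z|<10\Theta\}$, and for $\mathcal I$ the real $z$ with $|z|\le4\Theta$ and
$\xi+zv\in\Xi$. At $z_0=i\Theta$ all entries of $D$ in the box have modulus $\ge\Theta/2$, so the
inverse has norm $\le1$. The conclusion is the same as in class 2.

\smallskip
By \eqref{size}, classes 2 and 3 involve at most $K^C$ sites. So the union $E'$ of their
exceptional sets has measure $\le K^{-2}$.

\smallskip
{\it 4. $|k(\nu)|\ge K^{C_2}$.} These sites are covered by Proposition~\ref{far}, with the
exceptional set $E$.

\smallskip
Let $\xi\in\Xi_r\setminus(E\cup E')$ and $N=(\log M_{r+1})^b$. Since $N^4\le M_r$, we have
$\xi\in\Xi(N)$. So, by the four cases, every site of $\Lambda_{M_{r+1}}$ is $N$-good for
$L^\sharp$. Since $e^N\varepsilon_r^{1/2}=o(1)$, \eqref{close} shows that (G) holds with
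$\xi_0=\xi$. Hence $\xi\in\Xi_{r+1}$.

By induction, every $\xi\in\Xi\setminus(E\cup E')$ lies in all the $\Xi_r$. For such $\xi$ the
limit $U$ is real, and it satisfies $F^\sharp(U)=0$ and $\|U-U^\circ\|_1\lsim K^{-\gamma}$.
Lemma~\ref{noether} gives $F(U)=0$, and Proposition~\ref{far} gives the independence of the
frequencies. \qed

\appendix
\section{Two estimates}

The first is a form of Cartan's estimate for matrices; compare \cite[Ch.~14]{B05}.

\begin{Lem}\label{cartan}
Let $\DD,\mathcal I,z_0,\tau$ be as in Proposition~\ref{base}, and let $B\ge2$, $q\ge1$. Let
$\cA(z)$, $z\in\DD$, be a holomorphic family of matrices on a space $Y\oplus Y^\perp$ with
$\dim Y\le q$. Assume that the block on $Y^\perp$ has an inverse of norm $\le B$, that the other
three blocks have norm $\le B$, and that $\|\cA(z_0)^{-1}\|\le B$. Then
$$\Leb\{z\in\mathcal I:\|\cA(z)^{-1}\|>e^s\}\le c^{-1}\exp\Big(-\frac{cs}{q\log B}\Big),$$
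where $c>0$ depends only on $\tau$.
\end{Lem}

\begin{proof}
Let $S(z)$ be the Schur complement on $Y$, and $h=\det S$. Then $\|S\|\le B^4$, and
$S(z_0)^{-1}$ is a block of $\cA(z_0)^{-1}$. Hence
$$|h|\le B^{4q},\qquad|h(z_0)|\ge B^{-q},\qquad\|\cA^{-1}\|\le B^{10q}/|h| .$$
Cartan's estimate \cite[Lecture 11]{L}, applied along a chain of discs, says the following. If
$g$ is holomorphic on $\DD$, $|g|\le1$ and $|g(z_0)|\ge e^{-a}$, then $|g|\ge e^{-at}$ on
$\mathcal I$ outside a set of measure $\le c^{-1}e^{-ct}$. Apply this to $g=B^{-4q}h$.
\end{proof}

\begin{Lem}\label{curve}
Let $P(t,\theta)$ be a real polynomial of degree $\le B$ which is monic in $\theta$. Assume that,
for $t$ in an interval $\mathcal I$, its real roots satisfy $|\theta|\le B$. Let $R>0$. Then, for
$t\in\mathcal I$ outside a set of measure $O(B^3/R)$, the real roots lie on the graphs of $O(B^3)$
$R$-Lipschitz functions on $\mathcal I$.
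\end{Lem}

\begin{proof}
We may assume that $P$ is square-free. Remove from $\mathcal I$ the zeros of its discriminant. For
each irreducible factor $P'$ which does not divide $\partial_tP'\pm R\,\partial_\theta P'$, remove
also the $t$-coordinates of the common zeros of these two polynomials. By B\'ezout's theorem,
$O(B^2)$ intervals remain.

On each of them the real roots are given by at most $B$ analytic functions. Each of these has slope
of modulus $\le R$ throughout, or $>R$ throughout. If the second case occurs, the interval has
length $\le2B/R$, and we discard it. The remaining functions extend to $\mathcal I$ with the same
Lipschitz constant.
\end{proof}

\end{document}
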